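\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\pd}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Anomalous Dissipation with No-Slip Walls]
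{Anomalous Dissipation for a Rigid Ball in an Unforced Viscous Fluid with No-Slip Walls}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove anomalous dissipation for the incompressible Navier-Stokes equations coupled with a free rigid ball, in dimensions two and three, with no-slip conditions and no external force. The geometry, the mass and the smooth initial data do not depend on the viscosity. The ball moves towards a fixed sharp-edged tube of the same radius. If it is heavy, nearly all the energy is dissipated close to a single instant and close to the edge. The proof extends up to contact the boundary layer method of Kato, which was used away from contact by Sueur [Comm. Math. Phys., {\bf 316} (2012), 783-808].
\end{abstract}

\maketitle

\section{Introduction}

This paper gives an example of an incompressible flow with no-slip walls, receiving no energy from outside, whose viscous dissipation stays bounded from below as the viscosity $\nu$ tends to zero. The fluid has density one and lies in the torus $\T=(\R/L\Z)^N$, with $N\in\{2,3\}$ and $L\geq 10$. It surrounds a fixed tube and a free ball. We write
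$$z=(x,y)\in\R\times\R^{N-1},\qquad r=|y|,\qquad s=\frac{r^{N-1}-1}{N-1},\qquad e=(1,0).$$
The tube is the set
$$K=\{0\leq x\leq 1,\ 0\leq s\leq f(x)\},$$
where $f\in C^2(\R)$ vanishes outside $(0,1)$ and $0\leq f\leq 1$. Its inner radius is one and its edge $\Gamma=\{x=0,\ r=1\}$ is sharp. For $f=0$ it is a piece of a cylinder if $N=3$, and a pair of parallel plates if $N=2$. The ball (a disk if $N=2$) is homogeneous, has radius one and mass $m$, and obeys Newton's laws. We consider flows which are symmetric under the reflections $y_i\mapsto -y_i$. The center of the ball is then a point $-h(t)e$ of the axis, and its velocity is $U(t)e$ with $U=-h'$. We fix $h(0)=a\in(0,L/2]$. The velocity $u$ of the fluid is extended by $Ue$ in the ball and by $0$ in $K$, and we study
$$\cD(T)=\nu\int_0^T\!\!\int_\T|\na u|^2\,dz\,dt .$$

The role of this quantity in the presence of walls was identified by Kato \cite{kato}. In a smooth fixed domain, the Navier-Stokes solutions converge in the energy norm to a smooth Euler solution if and only if the dissipation in a boundary strip of width $\nu$ tends to zero. Sueur \cite{sueur} extended this criterion to one smooth rigid body in the whole space, and pointed out that collisions may be very different in the viscous and inviscid models. These results do not say whether the dissipation can have a positive limit. Such a behavior, called anomalous dissipation, has been obtained on the torus with forces depending on $\nu$, see for instance \cite{bdl,ches,chespeng}. Yang, Martinez, Mazzucato and Vasseur \cite{ymmv} obtained a positive limit when the fluid is sucked through the boundary. They note in \cite[Remark 1.3]{ymmv} that no rigorous deterministic example was known to them with the no-slip condition on impermeable walls. A fluid driven by its boundary is the subject of the recent preprint \cite{driven}.

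In our example the walls are impermeable, the tube is at rest, there is no force, and nothing depends on $\nu$ except the solution. To our knowledge it is the first example with these properties. Below, $\cH_a$ is the space of symmetric initial velocities of finite energy (Subsection \ref{fields}), and a weak solution is a symmetric solution of Leray-Hopf type (Definition \ref{weak}). Such solutions exist on every time interval, and the ball never touches the tube (Theorem \ref{exist}). Our first result concerns a ball of any mass carried by a uniform stream.

\begin{theorem}\label{stream}
Let $f=0$, $m>0$ and $T>a$. There exists $c>0$ such that, if $0<\nu\leq c$, $u_0\in\cH_a$ and $\|u_0-e\|_{L^2}\leq c$, then every weak solution on $[0,T]$ with initial velocity $u_0$ satisfies
$$\nu\int_0^T\!\!\int_\T|\na u|^2\,dz\,dt\geq c .$$
\end{theorem}

One can take $u_0=e$, or a fixed $C^\infty$ field vanishing near the tube (Subsection \ref{data}). When the ball is heavy, the thickness of the tube and the initial state of the fluid are arbitrary, and we can say how much energy is lost, when and where. We denote by $E_0$ the initial kinetic energy of the fluid and the ball, and we set $\kappa=28/3$ if $N=2$, $\kappa=28\pi/3$ if $N=3$.

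\begin{theorem}\label{heavy}
Let $f$ be as above and let $u_0\in\cH_a$ be equal to $e$ on the ball. Let $T>a$ and $0<\eta<\min(a,T-a)$. There exists $m_0$ such that, for all $m\geq m_0$ and all $\nu\in(0,1]$, every weak solution on $[0,T]$ with initial velocity $u_0$ has the following properties:
\begin{itemize}
\item[(a)] $\displaystyle \nu\int_{a-\eta}^{a+\eta}\!\!\int_{\dist(z,\Gamma)<\eta}|\na u|^2\,dz\,dt\geq(1-\eta)E_0$;
\item[(b)] $|U(t)-1|\leq\eta$ for $t\leq a-\eta$, and $|U(t)|\leq\eta$ for $t\geq a+\eta$;
\item[(c)] $\bigl|\kappa\nu\log(1/h(\tau))-m\bigr|\leq\eta m$ at some time $\tau\in[a-\eta,a+\eta]$.
\end{itemize}
\end{theorem}

Since $m_0$ does not depend on $\nu$, we may fix $m$ and let $\nu\to0$. The energy inequality gives $\cD(T)\leq E_0$, so the bound (a) is the best possible up to $\eta$. The ball behaves as in an inelastic impact, although by (c) it is slowed down at a positive distance from the edge, exponentially small in $1/\nu$.

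It is well known that viscosity can prevent collisions. This was proved by Hesla \cite{hesla} and Hillairet \cite{hill} in dimension two and by Hillairet and Takahashi \cite{ht} in dimension three, whereas collisions do occur in an ideal fluid \cite{mr}. The absence of contact alone does not give a lower bound on $\cD(T)$ which is uniform in $\nu$: the ball could rebound, or transfer its energy to eddies. To exclude this we have to control the convective term uniformly in $\nu$ and $h$. Moreover, we cannot use the convergence to the Euler flow before the time $a$, which we do not know.

Our method joins two existing ideas. From Kato \cite{kato} we take a test function with a layer of width $\nu$, for which Hardy's inequality bounds the convective term by the dissipation. From \cite{hill,ht} we take the use of an approximate Stokes flow in the gap as a test function, and we compute the drag variationally, as in \cite{gvh,hk}. The new point is to construct one field which has both properties up to contact. Its layer becomes thinner as it enters the gap, and it carries around the tube the flux which is optimal in the gap. Testing the equations with it shows that the sum of a momentum and of $\kappa\nu\log(1/h)$ is almost conserved, with an error controlled by the dissipation and the energy of the fluid.

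We also mention that rebound at small viscosity was studied in reduced models by Gravina, Schwarzacher, Sou\v cek and T\r uma \cite{gsst}. Our results concern the full equations, but they use the sharp edge, the equality of the two radii and the symmetry. They do not decide whether anomalous dissipation occurs for a fluid alone in a smooth fixed domain, and we neither use nor prove uniqueness.

Four sections follow. Section 2 is stationary: we estimate the drag near the edge and construct the test field. Section 3 formulates the evolution problem. In Section 4 we derive the momentum balance and the absence of contact. Theorems \ref{stream} and \ref{heavy} are proved in Section 5, whose last subsection gives the existence of weak solutions. A list of notations precedes the references.

\section{The Stokes drag near the edge}

In this section $C$ denotes constants which depend only on $L$ and $f$. Throughout the paper $\|\cdot\|$ is the norm of $L^2(\T)$.

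\subsection{Admissible vector fields}\label{fields}\

Let $B_h$ be the closed unit ball centered at $-he$. It is disjoint from $K$ for $h\in I=(0,L-1)$. We denote by $\cA_h$ the space of Lipschitz divergence free fields on $\T$ which vanish on $K$ and coincide with a rigid velocity field on $B_h$. A field $u$ is {\it symmetric} if $u(Sz)=Su(z)$ for each reflection $S:y_i\mapsto-y_i$. Let $\cV_h$ and $\cH_h$ be the closures, in $H^1(\T)$ and $L^2(\T)$ respectively, of the set of symmetric elements of $\cA_h$.

A symmetric rigid field is a multiple of $e$, so each $u\in\cH_h$ equals $Ue$ on $B_h$ for some $U\in\R$. As $K$ contains a piece of hypersurface, Poincar\'e's inequality gives
\begin{equation}\label{poinc}
|U|+\|u\|\leq C\|\na u\|\qquad\text{for }u\in\cV_h .
\end{equation}

We use the coordinates $(x,s,\theta)$, where $\theta=y/r\in S^{N-2}$. Then $dz=dx\,ds\,d\theta$ and $\pd_r=r^{N-2}\pd_s$. The measure of $S^{N-2}$ is $\omega_2=2$ or $\omega_3=2\pi$, so that $\kappa=14\,\omega_N/3$. To a function $\Psi(x,s)$ we associate the symmetric divergence free field
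$$\cC\Psi=\pd_s\Psi\,e-r^{2-N}\pd_x\Psi\,e_r,\qquad e_r=(0,\theta).$$
For example $\cC s=e$. On $\{-1/4\leq s\leq3\}$ the change of coordinates is smooth and nondegenerate. For functions of $(x,s)$, the symbol $\na$ stands for $(\pd_x,\pd_s)$.

Outside $K$, and for $|x|<2$, we define
$$p=\begin{cases}s-f(x)&\text{if }s>0,\\ s&\text{if }s\leq0,\end{cases}
\qquad d=\bigl(p^2+\dist(x,[0,1])^2\bigr)^{1/2}.$$
Since $f$ vanishes outside $(0,1)$, the function $p$ is $C^2$ outside $K$, with bounded derivatives. The function $d$ is positive and locally $C^{1,1}$ outside $K$, and where $d\leq1$ we have
\begin{equation}\label{dd}
|\na d|\leq C,\qquad |\na^2d|\leq C/d .
\end{equation}
For $0<\delta\leq1/8$, the set $\{d<\delta\}$, which is disjoint from $K$ by definition, has measure at most $C\delta$.

\begin{lemma}\label{hardy}
For $h\in I$ and $u\in\cV_h$ we have $\displaystyle\int_{\{d<1/8\}}\frac{|u|^2}{d^2}\,dz\leq C\|\na u\|^2$.
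\end{lemma}

\begin{proof}
By density we may assume that $u$ is Lipschitz, and we fix $\theta$. For $0<x<1$ we have $d=|p|$, and we apply the one-dimensional Hardy inequality in $s$ on each side of $K$. For $x<0$, $d$ is the distance to the origin of the $(x,s)$ plane. The circle of radius $\ell<1/8$ about the origin contains the point $(\ell,0)$ of $K$, where $u$ vanishes. Hence the integral of $|u|^2$ on this circle is at most $C\ell^2$ times that of $|\na u|^2$. We divide by $\ell^2$ and integrate in $\ell$. The region $x>1$ is treated in the same way, with circles about $(1,0)$.
\end{proof}

\subsection{The flow in the gap}\

With $\xi=x+h$, the ball $B_h$ is the set $\{|\xi|\leq1,\ s\leq-g(\xi)\}$, where $g(\xi)=1-\sqrt{1-\xi^2}$ if $N=2$ and $g(\xi)=\xi^2/2$ if $N=3$. In both cases
\begin{equation}\label{g}
\xi^2/2\leq g(\xi)\leq\xi^2,\qquad g(\xi)=\xi^2/2+O(\xi^4).
\end{equation}
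For $0<b\leq1/4$ we set $Z_b=\{0<x<b,\ -b<s<0\}$.

\begin{lemma}\label{lower}
Let $h\in I$ and let $u\in\cV_h$ be equal to $Ue$ on $B_h$. Then
$$\int_{Z_b}|\na u|^2\,dz\geq\Bigl(\frac{\kappa}{h}-\frac Cb\Bigr)U^2 .$$
\end{lemma}

\begin{proof}
We may assume that $u$ is Lipschitz. We may also assume that $h/b$ is smaller than a fixed small constant, because otherwise the right-hand side is nonpositive for $C$ large. Then $g=g(x+h)\leq4b^2\leq b$ for $0<x<b$, so the gap $\{0<x<b,\ -g<s<0\}$ lies in $Z_b$.

Fix $x\in(0,b)$ and let $w(t)$, $0\leq t\leq g$, be the mean over $\theta$ of $u\cdot e$ at $s=-t$. We have $w(0)=0$ and $w(g)=U$. The flux of $u$ through the section $\{r<1\}$ of the tube does not depend on $x$, hence
$$\int_0^g w\,dt=Ug+Q$$
with a number $Q$ independent of $x$. It follows that $\int_0^gw'\,dt=U$ and $\int_0^g(1-2t/g)w'\,dt=U+2Q/g$. The functions $1$ and $1-2t/g$ are orthogonal in $L^2(0,g)$, with squared norms $g$ and $g/3$. By Bessel's inequality,
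$$\int_0^g|w'|^2dt\geq\frac{U^2+3(U+2Q/g)^2}{g}=\frac{4U^2}{g}+\frac{12UQ}{g^2}+\frac{12Q^2}{g^3}.$$
In the gap $r^{2(N-2)}\geq1-2g$. Using Jensen's inequality in $\theta$, and then minimizing in $Q$, we obtain
\begin{align*}
\int_{Z_b}|\na u|^2\,dz&\geq\omega_N\bigl(4J_1U^2+12J_2UQ+12J_3Q^2\bigr)\\
&\geq\omega_N\Bigl(4J_1-\frac{3J_2^2}{J_3}\Bigr)U^2,
\end{align*}
where, by \eqref{g},
$$J_i=\int_h^{h+b}\frac{1-2g(\xi)}{g(\xi)^i}\,d\xi=\frac{2^i\,h^{1-2i}}{2i-1}\bigl(1+O(h/b)\bigr),\qquad i=1,2,3 .$$
Therefore $4J_1-3J_2^2/J_3=(8-10/3)h^{-1}+O(1/b)$, which is the result.
\end{proof}

\subsection{A layer of variable thickness}\label{layer}\

In the previous proof the optimal flux is $Q=-J_2U/(2J_3)$, which is close to $-\frac5{12}h^2U$. We now construct a field which has this flux and the optimal profile in the narrow part of the gap, and which is a boundary layer of width $\delta$ elsewhere.

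Let $0<h\leq L/2$ and $0<\delta\leq1/8$. For such $h$, the only periodic copy of the ball which can meet $\{d<\delta\}$ is the one centered at $x=-h$. We put
$$\ell=\sqrt{x^2+s^2},\qquad
j=\begin{cases}0&\text{if }x\geq0\text{ and }s\leq0,\\ \ell+s&\text{otherwise,}\end{cases}$$
$$\gamma=\tfrac12(x+h)^2,\qquad \mu=\gamma+j>0 .$$
The function $\ell+s$ and its gradient vanish on $\{x=0,\ s<0\}$. Hence $j$ is locally $C^{1,1}$ outside the half-line $\{x\geq0,\ s=0\}$, with $|\na j|\leq2$ and $|\na^2j|\leq C/\ell$. The function $\mu$ is approximately the width of the gap inside the tube, and the term $j$ makes it grow linearly in the other directions.

Let $\chi(x)$ be smooth, with $0\leq\chi\leq1$, $\chi=1$ for $x\leq1/2$ and $\chi=0$ for $x\geq3/4$. Outside $K$ we define the thickness $\lambda$, the scaled distance $\sigma$ and the layer $\cL$ by
\begin{equation}\label{lambda}
\frac1\lambda=\frac1\delta+\frac{\chi(x)}{\mu},\qquad\sigma=\frac d\lambda,\qquad\cL=\{\sigma<1\}.
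\end{equation}
The part of the above half-line where $\chi\neq0$ lies in $K$, so $\lambda$ and $\sigma$ are locally $C^{1,1}$ outside $K$. In $\cL$ we have $d<\lambda\leq\delta$. We also introduce
$$q=-\frac5{12}\,\frac{\delta h^2}{\delta+h^2},\qquad G=\cL\cap\{0\leq x\leq1/2,\ s<0\}.$$

\begin{lemma}\label{thick}
The layer $\cL$ does not meet $B_h$, and $\cL\cup K$ is a neighborhood of $K$. Moreover:
\begin{itemize}
\item[(a)] $|\na\lambda|+|\pd_h\lambda|\leq C$ and $|\na^2\lambda|+|\na\pd_h\lambda|\leq C/d$ in $\cL$;
\item[(b)] $|q|\leq C\lambda$ in $\cL$;
\item[(c)] $1/\lambda\leq C/\delta+C/(h^2+\ell)$ in $\cL\setminus G$.
\end{itemize}
\end{lemma}

\begin{proof}
At a point of $B_h$ where $d<\delta$, \eqref{g} gives $\gamma\leq-s\leq d<1/8$. Thus $x<1/2$ and $\chi=1$. Whatever the sign of $x$, we have there $\mu\leq-s+j=d$, hence $\sigma\geq d/\mu\geq1$. This proves the first claim. For $x\geq-h/2$ we have $\mu\geq h^2/8$, so $\lambda$ is bounded from below near $K$. Thus $\sigma\to0$ at $K$, which proves the second claim.

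Where $x\geq1/2$ we have $\mu\geq1/8$ and $\ell\geq1/2$. Then $\delta/2\leq\lambda\leq\delta$, and the derivatives of $\chi/\mu$ of order at most two are bounded. This gives (a), (b) and (c) in that region.

We now consider the part of $\cL$ where $x\leq1/2$. There $\lambda=\delta\mu/(\delta+\mu)$. As a function of $\mu$, it has a first derivative at most $1$ and a second derivative bounded by $2/\delta\leq2/d$. The first derivatives of $\mu$ in $(x,s,h)$ are bounded. Its second derivatives are bounded by $C+C/\ell\leq C/d$, because $d\leq\ell$. This proves (a).

If $x<-h/2$, then $\mu\geq\lambda>d\geq h/2\geq h^2/L$. Together with the case $x\geq-h/2$, this shows that $\mu\geq h^2/C$. Hence $1/\lambda\leq C(\delta^{-1}+h^{-2})\leq C/|q|$, which is (b). Finally, outside $G$ we have either $s\geq0$, and then $\mu\geq j\geq\ell$, or $x<0$, and then $\mu\geq\lambda>d=\ell$. So $\mu\geq(h^2+\ell)/C$, which gives (c).
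\end{proof}

Let $\zeta(s)$ be smooth, equal to $1$ for $s\leq2$ and to $0$ for $s\geq3$. Outside $K$ we set
\begin{equation}\label{Psi}
\Psi=s+\zeta(s)(p-s)+(1-\sigma)_+^2\bigl(q(1+2\sigma)-p\bigr).
\end{equation}
Our test field $\Phi=\Phi_{h,\delta}$ is equal to $\cC\Psi$ outside $K$ and to $0$ on $K$. It equals $e$ outside $\{-1/8\leq x\leq9/8,\ -1/8\leq s\leq3\}$, and we extend it by $e$ to the whole torus. From now on we use the notation
$$\Lambda(h)=\log(2+1/h)\geq\log2 .$$

\begin{proposition}\label{test}
The field $\Phi$ is a symmetric element of $\cA_h$, equal to $e$ on $B_h$. For fixed $\delta$ and $h_0>0$, it is Lipschitz in $(h,z)\in[h_0,L/2]\times\T$. Moreover:
\begin{itemize}
\item[(a)] $|\Phi|\leq C$ everywhere, and $|\na\Phi|+|\pd_h\Phi|\leq C/\lambda\leq C/d$ a.e. in $\cL$;
\item[(b)] $\pd_h\Phi=0$ and $|\na\Phi|\leq C$ a.e. outside $\cL$; if $f=0$, then $\Phi=e$ a.e. outside $\cL$;
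\item[(c)] $\|\na\Phi\|^2\leq\kappa/h+C\bigl(1/\delta+\Lambda(h)\bigr)$.
\end{itemize}
\end{proposition}

\begin{proof}
The function $(1-\sigma)_+^2$ is $C^{1,1}$ in $\sigma$, so $\Phi$ is locally Lipschitz in $(h,z)$ outside $K$. Outside $\cL\cup K$ it equals $\cC(s+\zeta(s)(p-s))$. This gives (b), and $\Phi=e$ on $B_h$.

In $\cL$ we have $\zeta=1$, and \eqref{Psi} reads
$$\Psi=p\,\alpha(\sigma)+q\,\beta(\sigma),\qquad\alpha=2\sigma-\sigma^2,\qquad\beta=1-3\sigma^2+2\sigma^3 .$$
Let $\pd$ be one of $\pd_x,\pd_s,\pd_h$. By \eqref{dd} and Lemma \ref{thick}(a), $|\pd\sigma|\leq C/\lambda$ and $|\na\pd\sigma|\leq C/(d\lambda)$. We also have $|\alpha|+|\beta'|\leq C\sigma$, $|p|\leq d=\sigma\lambda$, $|q|\leq C\lambda$ and $|\pd_hq|\leq C$. Consequently $|\na\Psi|\leq C\sigma$ and
$$|\na\pd\Psi|\leq\frac C\lambda+Cd\Bigl(\frac1{\lambda^2}+\frac1{d\lambda}\Bigr)+C\lambda\Bigl(\frac1{\lambda^2}+\frac\sigma{d\lambda}\Bigr)\leq\frac C\lambda .$$
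This proves (a), and shows that $\Phi$ tends to $0$ at $K$. By Lemma \ref{thick}(b), the derivatives of $\Phi$ are bounded outside $K$ for fixed $\delta$ and $h\geq h_0$. Thus $\Phi$ is Lipschitz. Its divergence vanishes almost everywhere, so $\Phi\in\cA_h$.

It remains to prove (c). By (a), (b) and Lemma \ref{thick}(c),
$$\int_{\T\setminus G}|\na\Phi|^2dz\leq C+\frac{C|\cL|}{\delta^2}+C\int_0^2\frac{\ell\,d\ell}{(h^2+\ell)^2}\leq\frac C\delta+C\Lambda(h).$$
In $G$ the function $\lambda=\delta\gamma/(\delta+\gamma)$ depends only on $x$, and $p=s=-\lambda\sigma$. From $\gamma'^2=2\gamma$ and $\gamma''=1$ we find $\lambda'^2\leq2\lambda$ and $|\lambda''|\leq5$. The ratio $k=q/\lambda$ is bounded, and $\Psi/\lambda$ is a polynomial in $\sigma$ and $k$. Therefore
$$|\pd_x\Psi|+|\pd_x^2\Psi|\leq C,\qquad|\pd_x\pd_s\Psi|\leq C\lambda^{-1/2},$$
$$\pd_s^2\Psi=-\frac1\lambda\bigl(1+3(1+2k)(1-2\sigma)\bigr).$$
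For a field $\Phi=\Phi_1e+\Phi_re_r$ whose components depend only on $(x,r)$, the quantity $|\na\Phi|^2$ is the sum of $(N-2)\Phi_r^2/r^2$ and of the squares of the derivatives of $\Phi_1,\Phi_r$ in $x$ and $r$. As $r\leq1$ in $G$, we get $|\na\Phi|^2\leq|\pd_s^2\Psi|^2+C/\lambda$. An integration over $-\lambda<s<0$ yields
$$\int_G|\na\Phi|^2dz\leq\omega_N\int_0^{1/2}\Bigl(\frac1\gamma+\frac1\delta\Bigr)\bigl(1+3(1+2k)^2\bigr)dx+C .$$
Let $k_0=-5h^2/(12\gamma)$, so that $k=k_0(\delta+\gamma)/(\delta+h^2)$. Since $\gamma\geq h^2/2$ for $x\geq0$, we have $|k_0|\leq1$ and $|k-k_0|\leq\gamma/\delta$. The last integral is then bounded by $C/\delta$ plus
$$\int_0^\infty\frac{4+12k_0+12k_0^2}{\gamma}\,dx=\Bigl(8-\frac{20}3+\frac{10}3\Bigr)\frac1h=\frac{14}{3h}.$$
This completes the proof.
\end{proof}

\subsection{Comparison with the Stokes flow}\

The leading terms in Lemma \ref{lower} and Proposition \ref{test}(c) are the same. This allows us to compute the viscous force without estimating any pressure.

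\begin{proposition}\label{stokes}
Let $0<h\leq L/2$, $0<\delta\leq1/8$, and let $u\in\cV_h$ be equal to $Ue$ on $B_h$. Then
$$\Bigl|\int_\T\na u:\na\Phi_{h,\delta}\,dz-\frac{\kappa U}{h}\Bigr|\leq C\bigl(\delta^{-1/2}+\Lambda(h)\bigr)\|\na u\| .$$
\end{proposition}

\begin{proof}
By \eqref{poinc}, $\|\na\cdot\|$ is a Hilbert norm on $\cV_h$. Let $\Phi^*$ be the element of smallest norm among those equal to $e$ on $B_h$, and let $R=\|\na\Phi^*\|^2$. Lemma \ref{lower} with $b=1/4$ and Proposition \ref{test}(c) with $\delta=1/8$ give
$$-C\leq R-\kappa/h\leq C\Lambda(h).$$
The field $\Phi^*$ is orthogonal to every element of $\cV_h$ which vanishes on $B_h$, in particular to $u-U\Phi^*$ and to $\Phi-\Phi^*$. Hence $\int\na u:\na\Phi^*=UR$ and
$$\|\na(\Phi-\Phi^*)\|^2=\|\na\Phi\|^2-R\leq C\bigl(1/\delta+\Lambda(h)\bigr).$$
We conclude with the Cauchy-Schwarz inequality and \eqref{poinc}.
\end{proof}

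\section{Flow with a free ball}

\subsection{The initial-boundary value problem}\

Let $B(t)$ be the ball, $X(t)$ its center and $u_B$ its rigid velocity field. The fluid occupies $F(t)=\T\setminus(K\cup B(t))$. We denote by $\Pi$ the pressure, by $\Sigma=-\Pi\,\mathrm{Id}+\nu(\na u+\na u^t)$ the stress, by $\hat n$ the normal pointing out of the fluid, and by $|B|$ the volume of the unit ball. The equations are
\begin{equation}\label{NS}
\left\lbrace\begin{aligned}
&\pd_tu+u\cdot\na u-\nu\Delta u+\na\Pi=0,\quad\diver u=0\quad\text{in }F(t),\\
&u=0\ \text{ on }\pd K,\qquad u=u_B\ \text{ on }\pd B(t),\\
&mX''=-\int_{\pd B(t)}\Sigma\hat n,\\
&\frac{m}{|B|}\frac{d}{dt}\int_{B(t)}(z-X)\wedge u_B\,dz=-\int_{\pd B(t)}(z-X)\wedge\Sigma\hat n .
\end{aligned}\right.
\end{equation}
We use the usual weak formulation, with test fields which are rigid on the ball. Let $\rho_h$ be the function equal to $m/|B|$ on $B_h$ and to $1$ elsewhere. We always assume that $0<\nu\leq1$.

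\begin{definition}\label{weak}
Let $u_0\in\cH_a$. A {\it weak solution} on $[0,T]$ consists of a Lipschitz function $h:[0,T]\to I$ with $h(0)=a$ and of a field $u\in C_w([0,T];L^2(\T))\cap L^2(0,T;H^1(\T))$ with $u(0)=u_0$, such that:
\begin{itemize}
\item[(a)] $u(t)\in\cV_{h(t)}$ for almost every $t$, $u(t)=U(t)e$ on $B_{h(t)}$ for every $t$, and $h'=-U$;
\item[(b)] for every Lipschitz field $\vf$ on $[0,T]\times\T$ with $\vf(t)\in\cA_{h(t)}$ for all $t$, and for every $t$,
$$\Bigl[\int_\T\rho_hu\cdot\vf\Bigr]_0^t=\int_0^t\!\!\int_\T\bigl(\rho_hu\cdot\pd_t\vf+\rho_h\,u\otimes u:\na\vf-\nu\na u:\na\vf\bigr);$$
\item[(c)] the energy $E(t)=\frac12\int_\T\rho_{h(t)}|u(t)|^2dz$ satisfies $E(t)+\cD(t)\leq E_0=E(0)$ for every $t$.
\end{itemize}
\end{definition}

The test fields are not required to be symmetric, so no constraint is imposed on the ball: it stays on the axis by symmetry. The weak continuity of $u$ implies that $U$ is continuous. We will write
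$$E=\tfrac12mU^2+\tfrac12Y,\qquad Y(t)=\int_{F(t)}|u|^2dz .$$

\begin{theorem}\label{exist}
For all $m>0$, $\nu\in(0,1]$, $T>0$ and $u_0\in\cH_a$, there exists a weak solution on $[0,T]$.
\end{theorem}

This statement includes the absence of contact, since $h$ takes its values in $I$. As the walls are not Lipschitz, we give a proof in Subsection \ref{galerkin}.

\subsection{The initial data}\label{data}\

We check here that both main theorems apply to smooth data which satisfy the no-slip condition. Let $\vartheta$ be a smooth function, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. We choose a smooth $\iota:I\to(0,1)$ with $\iota(h)<\dist(B_h,K)$. We set $\vartheta_h(z)=\vartheta\bigl((|z+he|-1)/\iota(h)\bigr)$ and
\begin{equation}\label{W}
W_h=\Bigl(\vartheta_h+\frac{y\cdot\na_y\vartheta_h}{N-1},\ -\frac{y\,\pd_x\vartheta_h}{N-1}\Bigr).
\end{equation}
This field is smooth in $(h,z)$, symmetric and divergence free. It equals $e$ near $B_h$ and vanishes near $K$. In particular $u_0=W_a$ is allowed in Theorem \ref{heavy}.

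When $f=0$, consider for small $b>0$ the field
$$\cC\Bigl(s-s\,\vartheta\bigl(|s|/b\bigr)\,\vartheta\bigl(\dist(x,[0,1])/b\bigr)\Bigr).$$
It is smooth, vanishes near $K$, and is bounded independently of $b$. It equals $e$ outside a set of measure $O(b)$ which does not meet $B_a$. Hence it tends to $e$ in $L^2$ as $b\to0$. This shows that $e\in\cH_a$, and provides smooth data for Theorem \ref{stream}.

\section{{\it A priori} estimates}

\subsection{Momentum estimate}\

Given a weak solution and $0<\delta\leq1/8$, we define, as long as $h(t)\leq L/2$,
$$P(t)=\int_\T\rho_{h(t)}u(t)\cdot\Phi_{h(t),\delta}\,dz .$$
Since $\Phi$ is bounded and equals $e$ on the ball,
\begin{equation}\label{PU}
|P-mU|\leq CY^{1/2}.
\end{equation}

\begin{proposition}\label{momentum}
On any time interval where $h\leq L/2$, the function $P$ is absolutely continuous and
\begin{equation}\label{balance}
\frac{d}{dt}\Bigl(P+\kappa\nu\log\frac1h\Bigr)=P'+\frac{\kappa\nu U}{h}=\cR,
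\end{equation}
where
\begin{equation}\label{rest}
|\cR|\leq CY+C\delta\|\na u\|^2+C\bigl(\delta^{1/2}|U|+\nu\delta^{-1/2}+\nu\Lambda(h)\bigr)\|\na u\| .
\end{equation}
The constant $C$ depends only on $L$ and $f$. If $f=0$, the term $CY$ can be omitted.
\end{proposition}

\begin{proof}
By Proposition \ref{test}, we can use $\vf=\Phi_{h(t),\delta}$ in Definition \ref{weak}(b), after multiplication by a cutoff in time. The derivatives of $\vf$ vanish inside the ball and $P$ is continuous. So $P$ is absolutely continuous, with
$$P'=\int_\T u\cdot\pd_t\vf+\int_\T u\otimes u:\na\Phi-\nu\int_\T\na u:\na\Phi .$$
By Proposition \ref{test}(a), (b) and Lemma \ref{hardy}, the first term is bounded by
$$C|U|\int_\cL\frac{|u|}{d}\leq C|U|\,|\cL|^{1/2}\|\na u\|\leq C\delta^{1/2}|U|\,\|\na u\| .$$
In $\cL$ we have $|\na\Phi|\leq C/d\leq C\delta/d^2$. By Lemma \ref{hardy} again, the layer contributes at most $C\delta\|\na u\|^2$ to the second term. The rest of the fluid contributes at most $CY$, and nothing if $f=0$. The third term is given by Proposition \ref{stokes}.
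\end{proof}

The only dependence on $h$ in \eqref{rest} is through $\Lambda(h)$, and $\Lambda^2$ is integrable at $0$. We will use this through the following change of variables: if $U>0$ on $[0,t]$, then $h\leq a$ on this interval and
\begin{equation}\label{change}
\int_0^tU\,dt'\leq a,\qquad\int_0^tU\Lambda(h)^2dt'\leq\int_0^a\Lambda(h)^2dh\leq C .
\end{equation}

\subsection{Distance estimate}\

For fixed viscosity, the balance \eqref{balance} excludes contact, by the argument of \cite{hill,ht}.

\begin{proposition}\label{nocontact}
Given $m$, $\nu$, $T$ and $u_0$, there exists a compact interval $I_0\subset I$ such that, for every weak solution on $[0,T']$ with $T'\leq T$, the function $h$ takes its values in $I_0$.
\end{proposition}

\begin{proof}
In this proof the constants may depend on all the data, but not on $T'$ or on the solution. Let $h_0=\min(a,1)$, and suppose that $h(t_1)<h_0$. Let $t_0$ be the last time before $t_1$ at which $h=h_0$. We integrate \eqref{balance} from $t_0$, with $\delta=1/8$. The energy inequality bounds $U$, $Y$, $P$ and $\int\|\na u\|^2dt$, hence
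$$\Lambda(h(t))\leq C+C\int_{t_0}^t\|\na u\|\,\Lambda(h)\,dt'\qquad\text{for }t_0\leq t\leq t_1 .$$
Gronwall's lemma gives $\Lambda(h(t_1))\leq C$, which is a positive lower bound for $h$.

The reflection $x\mapsto1-x$ replaces $f$ by $f(1-\cdot)$ and $h$ by $L-1-h$. The above argument only concerns times where $h\leq1$, so it also applies to the reflected solution and bounds $L-1-h$ from below.
\end{proof}

\section{Dissipation in the vanishing viscosity limit}

\subsection{The uniform stream}\

If the dissipation were small, the tube would exert almost no drag. The flow would then remain close to the uniform stream, and would carry the ball into the tube.

\begin{proof}[Proof of Theorem \ref{stream}]
Here the constants may depend on $m$, $a$ and $T$, but not on $c$ or $\nu$. We fix $\eta\in(0,1/2]$ such that $(1-\eta)T>a$. Let $c\leq1$, and assume that
$$\nu\leq c,\qquad\|u_0-e\|\leq c,\qquad\cD(T)\leq c .$$
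We look for a contradiction when $c$ is small. We have $E_0\leq C$ and $|U(0)-1|\leq Cc<\eta$. Let $\tau$ be the largest time in $[0,T]$ such that $|U-1|\leq\eta$ on $[0,\tau]$. From $h(\tau)>0$ we deduce that $\tau<a/(1-\eta)<T$. Therefore $|U(\tau)-1|=\eta$.

We apply Proposition \ref{momentum} on $[0,\tau]$ with $\delta=\nu/8$. As $1/2\leq U\leq3/2$, Lemma \ref{lower} with $b=1/4$ gives
$$\frac{\kappa\nu U}{h}\leq\frac{2\kappa\nu U^2}{h}\leq2\nu\|\na u\|^2+C\nu .$$
Since $f=0$, \eqref{rest} gives $|\cR|\leq C\nu\|\na u\|^2+C\Lambda(h)\,\nu^{1/2}\|\na u\|$. Integrating \eqref{balance} and using \eqref{change}, we find
\begin{equation}\label{loss}
P(0)-P(\tau)\leq C\bigl(\cD(T)+\cD(T)^{1/2}+\nu\bigr)\leq Cc^{1/2}.
\end{equation}

Let $M(t)=\int_\T\rho_hu\cdot e\,dz$ be the total momentum. The field $\Phi-e$ is bounded and vanishes almost everywhere outside $\cL$, so $|M-P|\leq C\nu^{1/2}$. The total mass $\int_\T\rho_h\,dz$ is constant, and
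$$\frac12\int_\T\rho_h|u-e|^2dz=E-M+\frac12\int_\T\rho_h\,dz .$$
By the energy inequality and \eqref{loss},
\begin{align*}
\frac{m\eta^2}2&\leq\frac12\int_\T\rho_{h(\tau)}|u(\tau)-e|^2dz\\
&\leq\frac12\int_\T\rho_a|u_0-e|^2dz+M(0)-M(\tau)\leq Cc^{1/2}.
\end{align*}
This is impossible for $c$ small.
\end{proof}

\begin{remark}
For $f=0$, the constant field $u=e$, with constant pressure and $h=a-t$, solves the inviscid system and conserves the energy. The ball slides through the tube during $[a,a+1]$. The viscous solutions issued from $u_0=e$ satisfy instead $\int_0^TU\,dt<a$ and, for small $\nu$, $E(T)\leq E_0-c$.
\end{remark}

\subsection{The heavy ball}\

We now multiply the momentum balance by the velocity of the ball. The work of the drag $\kappa\nu U/h$ is, to leading order, the lower bound that Lemma \ref{lower} gives for the dissipation. This leaves almost no energy for the fluid.

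\begin{proof}[Proof of Theorem \ref{heavy}]
Here the constants may depend on $a$ and $u_0$, but not on $m$, on $\nu$ or on the small parameter $\eps\in(0,1/8]$ chosen below. We assume that $\eps^2<a$ and $m\geq\eps^{-5}$, and we take $\delta=\eps\nu$. For $\eps$ small, $E_0=m/2+Y(0)/2\leq m$, hence
$$U^2\leq2,\qquad Y\leq2m,\qquad\cD\leq m .$$
Let $\tau>0$ be the largest time in $[0,T]$ such that $U\geq\eps$ on $[0,\tau]$. For $t\leq\tau$ we introduce
$$\cD_*(t)=\int_0^t\frac{\kappa\nu U^2}{h}\,dt' .$$
By Lemma \ref{lower} with $b=1/4$ and \eqref{change},
\begin{equation}\label{DD}
\cD_*(t)\leq\cD(t)+C\leq Cm .
\end{equation}

We begin with the energy of the fluid. In \eqref{rest}, the last term is at most $C\eps^{-1/2}\Lambda(h)\nu^{1/2}\|\na u\|$. By Young's inequality,
\begin{equation}\label{rest2}
|\cR|\leq C\bigl(Y+\eps\nu\|\na u\|^2+\eps^{-2}\Lambda(h)^2\bigr)\qquad\text{on }[0,\tau].
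\end{equation}
Let $V=P/m$. By \eqref{PU} we have, for $\eps$ small,
\begin{equation}\label{VU}
|V-U|\leq Cm^{-1/2}\leq\eps^2\leq\eps U\qquad\text{on }[0,\tau].
\end{equation}
Multiplying \eqref{balance} by $V$, we obtain
$$-\frac{d}{dt}\frac{mV^2}{2}\leq(1+\eps)\frac{\kappa\nu U^2}{h}+2U|\cR| .$$
We integrate this inequality and use \eqref{change}, \eqref{DD}, \eqref{rest2}, \eqref{VU} and $\eps^{-2}\leq\eps m$. This gives
\begin{equation}\label{work}
\frac m2\bigl(1-U(t)^2\bigr)\leq\cD_*(t)+C\int_0^tUY\,dt'+C\eps m .
\end{equation}
On the other hand, the energy inequality reads
$$\frac12Y(t)+\cD(t)\leq\frac m2\bigl(1-U(t)^2\bigr)+\frac12Y(0).$$
When we combine these two inequalities with \eqref{DD}, the dissipation cancels and we are left with
$$Y(t)\leq C\int_0^tUY\,dt'+C\eps m .$$
Since $\int_0^\tau U\,dt\leq a$, Gronwall's lemma and \eqref{work} yield
\begin{equation}\label{main}
Y(t)\leq C\eps m,\qquad\frac m2\bigl(1-U(t)^2\bigr)\leq\cD_*(t)+C\eps m\qquad\text{for }t\leq\tau .
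\end{equation}

Next we locate $\tau$. Let $t_1$ be the largest time in $[0,\tau]$ such that $h(t_1)\geq\eps^2$. For $\eps$ small,
\begin{equation}\label{before}
\cD_*(t_1)\leq2\kappa\int_0^{t_1}\frac Uh\,dt\leq2\kappa\log\frac a{\eps^2}\leq\eps m .
\end{equation}
By \eqref{main} and the bound $U^2\leq2E_0/m$, we get
\begin{equation}\label{free}
|U-1|\leq C\eps\qquad\text{on }[0,t_1].
\end{equation}
For $\eps$ small, this implies $t_1\leq a/(1-C\eps)<T$ and $U(t_1)>\eps$. Hence $t_1<\tau$, so that $h(t_1)=\eps^2$ and $|t_1-a|\leq C\eps$. Since $h$ stays positive and $U\geq\eps$ on $[t_1,\tau]$, we have $\tau-t_1<\eps$. Thus $|\tau-a|\leq C\eps$. In particular $\tau<T$ for $\eps$ small, and $U(\tau)=\eps$.

Now \eqref{main} and \eqref{before} give $\cD_*(\tau)-\cD_*(t_1)\geq m/2-C\eps m$. We apply Lemma \ref{lower} with $b=\eps$ and find
$$\nu\int_{t_1}^\tau\!\!\int_{Z_\eps}|\na u|^2\geq\cD_*(\tau)-\cD_*(t_1)-\frac C\eps(\tau-t_1)\geq(1-C\eps)E_0 .$$
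The set $Z_\eps$ lies within distance $C\eps$ of $\Gamma$, so (a) holds for $\eps$ small. By the energy inequality, we then have $mU(t)^2/2\leq C\eps E_0$ for $t\geq\tau$. Together with \eqref{free}, this proves (b).

Finally, $\int_0^\tau\Lambda(h)^2dt\leq C/\eps$ by \eqref{change}. Thus \eqref{rest2} and \eqref{main} give
$$\int_0^\tau|\cR|\,dt\leq C\eps m+C\eps^{-3}\leq C\eps m .$$
By \eqref{VU}, $|P(0)-P(\tau)-m|\leq C\eps m$. Integrating \eqref{balance} over $[0,\tau]$, we conclude that
$$\bigl|\kappa\nu\log(1/h(\tau))-m\bigr|\leq C\eps m+\kappa|\log a|\leq C\eps m,$$
which gives (c). None of the smallness conditions on $\eps$ involves $\nu$ or $m$. We fix $\eps$ satisfying all of them and take $m_0=\eps^{-5}$.
\end{proof}

\subsection{Existence of weak solutions}\label{galerkin}\

We use Galerkin's method with a basis which follows the ball. No regularity of the walls is needed.

\begin{proof}[Proof of Theorem \ref{exist}]
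Let $W_h$ be the field \eqref{W}. For $h\in I$, we define $\Theta_h$ by $\pd_h\Theta_h=-W_h\circ\Theta_h$ and $\Theta_a=\mathrm{Id}$. These are smooth volume preserving diffeomorphisms of $\T$. They commute with the reflections, fix $K$ and translate $B_a$ onto $B_h$. The operator
$$S_hv=(D\Theta_h\,v)\circ\Theta_h^{-1}$$
is therefore an isomorphism from $\cA_a$, $\cV_a$, $\cH_a$ onto $\cA_h$, $\cV_h$, $\cH_h$, and it preserves the velocity of the ball. For $v\in\cV_a$, the map $h\mapsto S_hv$ is continuous into $H^1$ and $C^1$ into $L^2$, and $\|\pd_hS_hv\|\leq C\|v\|_{H^1}$ locally uniformly in $h$.

Let $(w_i)$ be linearly independent symmetric elements of $\cA_a$ whose span is dense in $\cV_a$. We look for $h^n(t)$ and $u^n=\sum_{i\leq n}c_i(t)\vf_i^n$, where $\vf_i^n=S_{h^n(t)}w_i$, such that $(h^n)'=-U^n$ and
\begin{equation}\label{gal}
\frac d{dt}\int_\T\rho_{h^n}u^n\cdot\vf_i^n=\int_\T\bigl(\rho_{h^n}u^n\cdot\pd_t\vf_i^n+u^n\otimes u^n:\na\vf_i^n-\nu\na u^n:\na\vf_i^n\bigr)
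\end{equation}
for $i\leq n$. Here $U^ne$ is the value of $u^n$ on the ball, $h^n(0)=a$, and $u^n(0)$ is the orthogonal projection of $u_0$ in $L^2(\rho_a\,dz)$. If $u$ and $\tilde u$ equal $Ue$ and $\tilde Ue$ on $B_h$, then
$$\int_\T\rho_hu\cdot\tilde u=\int_\T u\cdot\tilde u+(m-|B|)U\tilde U .$$
Hence the mass matrix of \eqref{gal}, which is positive definite, is $C^1$ in $h$. Peano's theorem gives a local solution. The same identity shows that $\frac d{dt}\int\rho_{h^n}|u^n|^2=2\int\rho_{h^n}u^n\cdot\pd_tu^n$. Multiplying \eqref{gal} by $c_i$ and summing, we obtain
\begin{equation}\label{galen}
\frac12\int_\T\rho_{h^n}|u^n(t)|^2+\nu\int_0^t\|\na u^n\|^2=\frac12\int_\T\rho_a|u^n(0)|^2\leq E_0 .
\end{equation}

Let $I_1\subset I$ be a compact interval whose interior contains $a$ and the interval $I_0$ of Proposition \ref{nocontact}. By \eqref{galen}, the solution can be continued up to the time $T_n$, defined as the minimum of $T$ and of the first time at which $h^n$ reaches $\pd I_1$. The functions $h^n$ are uniformly Lipschitz. Along a subsequence, $T_n\to T_*>0$ and $h^n\to h$ uniformly on each $[0,T']$ with $T'<T_*$.

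We pass to the limit on such an interval. The fields $v^n=S_{h^n}^{-1}u^n$ are bounded in $L^\infty(\cH_a)\cap L^2(\cV_a)$. For fixed $i$, the right-hand side of \eqref{gal} is bounded in $L^2(0,T')$, because $w_i$ is Lipschitz. After a diagonal extraction, the functions
$$\int_\T\rho_{h^n}u^n\cdot\vf_i^n=\int_\T\rho_a\,(D\Theta_{h^n}v^n)\cdot(D\Theta_{h^n}w_i)$$
thus converge uniformly in time. As $D\Theta_{h^n}\to D\Theta_h$ uniformly, $v^n(t)$ converges weakly in $\cH_a$, for every $t$, to a weakly continuous limit $v(t)$. It follows that $v^n\to v$ in $L^2(H^{-1})$ by dominated convergence, and in $L^2(L^2)$ by interpolation. Setting $u=S_hv$, we have $u^n\to u$ strongly in $L^2(L^2)$ and weakly in $L^2(H^1)$, and $U^n(t)\to U(t)$ for every $t$. This gives point (a) of Definition \ref{weak}, and point (c) by lower semicontinuity. It also gives point (b) for $\vf=S_h\psi$, when $\psi$ is a finite combination of the $w_i$ with coefficients $C^1$ in time.

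Such $\psi$ are dense in $L^4(\cV_a)\cap H^1(\cH_a)$, and both sides of (b) are continuous on this space since $u\in L^{8/3}(L^4)$. If $\vf$ is any symmetric test field, then $S_h^{-1}\vf$ belongs to this space, so (b) holds for $\vf$. A general test field can be replaced by its average under the group of reflections. This changes neither side of (b), because $u$ is symmetric.

We have obtained a weak solution on each $[0,T']$, so $h([0,T_*))\subset I_0$ by Proposition \ref{nocontact}. As the $h^n$ are uniformly Lipschitz, $h^n(T_n)\notin\pd I_1$ for large $n$. Therefore $T_n=T$ for large $n$, and the passage to the limit is valid on $[0,T]$.
\end{proof}

\section*{List of notations}

\subsection*{Domains:}\

$\T=(\R/L\Z)^N$ is the periodic box.

$K$ is the tube, of thickness $f$, and $\Gamma$ is its front edge.

$B_h$ is the unit ball centered at $-he$, for $h\in I=(0,L-1)$.

$F(t)$ is the fluid domain.

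$Z_b$ is a region of size $b$ inside the tube, next to $\Gamma$ (Lemma \ref{lower}).

$\cL$ is the layer \eqref{lambda} and $G$ is its part in the gap.

\subsection*{Functions:}\

$s$, $p$, $d$ are the radial coordinate, the normal coordinate and the modified distance to $K$ (Subsection \ref{fields}).

$\cC\Psi$ is the field with stream function $\Psi$.

$\cA_h$, $\cV_h$, $\cH_h$ are the spaces of admissible fields (Subsection \ref{fields}).

$\lambda$, $\sigma$, $q$ are the thickness, the scaled distance and the flux parameter of the layer, and $\Phi_{h,\delta}$ is the test field (Subsection \ref{layer}).

$\Lambda(h)=\log(2+1/h)$, and $\kappa=14\,\omega_N/3$ is the drag constant.

$U=-h'$ is the velocity of the ball and $P$ is the momentum tested against $\Phi$.

$E$ is the total energy, $Y/2$ the energy of the fluid and $\cD$ the dissipation.

\end{document}
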